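\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Near-Linear Rank Bounds for Free Actions\\ on Products of Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The rank conjecture predicts that $r\leq k$ whenever $(\bbZ/p)^r$ acts freely on a product of $k$ spheres. It is open for odd $p$. Suppose that the average dimension of the spheres is at most $\lambda$ times the smallest one. We prove that $r=O_\lambda(k\log\log k)$, uniformly in the prime and the dimensions, and that $r\leq(1+\varepsilon)k$ for simply connected products once $p\geq c(\lambda,\varepsilon)\log k$. Under a mild connectivity assumption we get $r\leq k^{1+o(1)}$ even when $\lambda$ grows polynomially in $k$. For odd-dimensional spheres we prove the conjecture itself when $p>\lambda k$.
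\end{abstract}

\section{Introduction}

By a theorem of P.~A.~Smith, the group $(\bbZ/p)^2$ has no free action on a sphere. The expected extension to products of spheres is one half of the rank conjecture of Benson and Carlson \cite{bc}.

\begin{conj}\label{conj}
A free action of $(\bbZ/p)^r$ on a finite-dimensional CW-complex $X\simeq S^{n_1}\times\dots\times S^{n_k}$ exists only if $r\leq k$.
\end{conj}

For $p=2$ this was recently proved, for finite complexes, by VandeBogert \cite{vdb}, so we assume throughout that $p$ is odd. Then the conjecture is known for spheres of equal dimension by Carlsson \cite{carlsson} and Adem--Browder \cite{ab}, and for $p>3\dim X$ by Hanke \cite{hanke}. Okutan and Yal\c c\i n \cite{oy} proved it when the differences $|n_i-n_j|$ are at most $l$ and the $n_i$ exceed an inexplicit bound depending on $k$, $l$ and the group.

Outside these cases the known upper bounds for $r$ are far from $k$. Browder's theorem \cite{browder} gives a bound of the size of $\dim X$, and the results of \cite{abim} give $r<2^k$. VandeBogert and Walker have announced the inequality $p^r\leq(\dim H^*(X;\bbF_p))^{p-1}$ for free simplicial actions (see \cite[Section 1]{vdb}), which gives $r\leq(p-1)k/\log_2p$. These bounds grow with the dimensions, exponentially with $k$, and with the prime, respectively.

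We prove bounds which are nearly linear in $k$, do not involve $p$, and depend on the size of the dimensions only through a ratio. Put
\[
n=\min_i n_i\geq1,\qquad d=n_1+\dots+n_k,\qquad \lambda=\frac{d}{kn}\geq 1.
\]
All actions on CW-complexes are cellular, and nothing is assumed about the action on homology. Logarithms are natural.

\begin{thm}\label{thm:main}
Let $G=(\bbZ/p)^r$ act freely on a finite-dimensional CW-complex $X\simeq S^{n_1}\times\dots\times S^{n_k}$, and put $\Theta=(700\lambda)^2\log(30k)$. Then

(i) $r\leq 89\,\lambda\, k\log\Theta$;

(ii) $r\leq k\cdot\max\{4\cdot12^m,\ \Theta^{2/m}\}$ for every integer $m$ with $1\leq m\leq n/2$.
\end{thm}

For bounded $\lambda$, part (i) is Conjecture \ref{conj} up to a factor $O(\log\log k)$. This covers the setting of \cite{oy} in all dimensions, since there $\lambda\leq1+l/n$. Part (ii) allows spheres of very different dimensions. With $m=\lceil\sqrt{\log\Theta}\,\rceil$ it gives $r\leq4\cdot12^mk$, provided $n\geq2m$. This is $k^{1+o(1)}$ when $\lambda$ is bounded by a power of $k$.

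The factor in front of $k$ tends to the conjectured value $1$ as soon as $p$ is large compared with $\log k$.

\begin{thm}\label{thm:sharp}
Let $G$ and $X$ be as in Theorem \ref{thm:main}, with $n\geq2$, and let $\varepsilon>0$. If
\[
p\geq(700\lambda)^{1+1/\varepsilon}\min\{n,\log(30k)\},
\]
then $r\leq(1+\varepsilon)k$.
\end{thm}

For larger primes and odd-dimensional spheres we obtain the exact bound, also for actions which are not free.

\begin{thm}\label{thm:exact}
Let $G=(\bbZ/p)^r$ act on a finite-dimensional CW-complex $X\simeq S^{n_1}\times\dots\times S^{n_k}$ with all $n_i$ odd. If $p>\lambda k=d/n$, then some isotropy subgroup has rank at least $r-k$. In particular, $r\leq k$ if the action is free.
\end{thm}

For odd-dimensional spheres this replaces Hanke's condition $p>3d$ by $p>d/n$. When $p>k$ it also shows that $n>(k-1)l$ suffices in the theorem of Okutan and Yal\c c\i n. We do not prove Conjecture \ref{conj} in full, and we have not optimized the constants.

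All three theorems come from lower bounds for the Poincar\'e series of the equivariant cohomology of $X$. The starting point is VandeBogert's idea of applying a Smith inequality to a cyclic power. For odd $p$, passing from $X$ to $X^p$ gains a factor $p^r$ at a cost of $2^{k(p-1)}$. We keep track of degrees in this inequality, and then replace $X^p$ by the free loop space of $X$, where the gain is the same and the cost is only about $p^k$. Maps from higher-dimensional tori give part (ii) of Theorem \ref{thm:main}. Smith-type inequalities for Hochschild homology, the algebraic counterpart of the free loop space, go back to Kaledin \cite{kaledin} and Lipshitz--Treumann \cite{lt}. Theorem \ref{thm:exact} is proved by building a model of $X$ one generator at a time, as Halperin \cite{halperin} and Hanke \cite{hanke} do in rational and tame homotopy theory. The range $d<pn$ is familiar from the work of Anick \cite{anick}.

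Section \ref{sect:series} collects estimates for Poincar\'e series. Section \ref{sect:smith} contains the graded Smith inequality, and Section \ref{sect:tori} applies it to maps from tori. The three theorems are proved in Section \ref{sect:proofs}.

\section{Poincar\'e Series of Orbit Spaces}\label{sect:series}

Cohomology has coefficients in $\bbF_p$ unless we say otherwise. For a graded vector space $V$ of finite type we write $P_V(t)=\sum_i\dim V^i\,t^i$, and for a space $Z$ we write $P_Z=P_{H^*(Z)}$. Inequalities between such series are inequalities between their values at $0<t<1$. We have
\[
H^*(BG)=\bbF_p[x_1,\dots,x_r]\otimes\Lambda(s_1,\dots,s_r),\qquad P_{BG}(t)=(1-t)^{-r},
\]
where the $s_j\colon G\to\bbF_p$ are the coordinates and $x_j$ is the Bockstein of $s_j$.

The second part of the next lemma is a count in the style of the Golod--Shafarevich inequality.

\begin{lem}\label{lem:serre}
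Let $F\to Z\to B$ be a fibration over a connected base, with $H^*(F)$ and $H^*(B)$ of finite type. Suppose that $\pi_1(B)$ acts on $H^*(F)$ through a finite $p$-group. Then $P_Z\leq P_BP_F$. If $F$ is connected and $Q$ is the image of $H^*(B)\to H^*(Z)$, then $P_Q\geq P_B\,(2-P_F)$ wherever these series converge.
\end{lem}

\begin{proof}
Each $H^j(F)$ has a filtration with trivial quotients, so the Serre spectral sequence satisfies $\dim E_2^{i,j}\leq\dim H^i(B)\dim H^j(F)$. This gives the first claim. The kernel of $H^*(B)\to H^*(Z)$ is filtered by the images of the differentials from the rows $j>0$. Hence its Poincar\'e series is at most $tP_B(P_F-1)\leq P_B(P_F-1)$.
\end{proof}

Until the proof of Theorem \ref{thm:exact}, $G$ and $X$ are as in Theorem \ref{thm:main}, and $Y=X/G$.

\begin{lem}\label{lem:browder}
We have $r\leq d+k\leq2d$.
\end{lem}

\begin{proof}
The indecomposables of $H^*(X;\mathbb{C})$ form a sum of $k$ characters of $G$, so the kernel $K$ of this representation has rank at least $r-k$. By complete reducibility $K$ fixes a set of algebra generators of $H^*(X;\mathbb{C})$. It therefore acts trivially on the torsion-free groups $H_j(X;\bbZ)$. Browder's theorem \cite{browder} (see also \cite[Theorem 4.2]{oy}) says that $|K|$ divides the product over $j\geq1$ of the exponents of $H^{j+1}(K;H_j(X;\bbZ))$. Each exponent divides $p$, and those with $j>d$ equal $1$. So $K$ has rank at most $d$.
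\end{proof}

\begin{prop}\label{prop:upper}
The series $P_Y$ is a polynomial of degree at most $d$. If $r\geq k$, then
\[
P_Y(1)\leq(6e\,d/r)^r.
\]
\end{prop}

\begin{proof}
Lemma \ref{lem:serre} for the Borel fibration gives $P_Y(t)\leq2^k(1-t)^{-r}$. Since $Y$ is finite-dimensional, there is a largest $j$ with $H^j(Y)\neq0$. Then $H^{j+1}(Y;N)=0$ for every finite $\bbF_pG$-module $N$. So the augmentation induces a surjection $H^j(X)=H^j(Y;\bbF_pG)\to H^j(Y)$, and $j\leq d$.

Now take $t=d/(d+r)$. We get
\[
P_Y(1)\leq t^{-d}P_Y(t)\leq(1+r/d)^d\,2^k(1+d/r)^r\leq\bigl(2e(1+d/r)\bigr)^r,
\]
and $1+d/r\leq3d/r$ by Lemma \ref{lem:browder}.
\end{proof}

\section{A Graded Smith Inequality}\label{sect:smith}

Let $C=(\bbZ/p)^m$ and $q=p^m$. In this section we use coefficients in $\bbF_q$, which changes no Poincar\'e series. Write
\[
H^*(BC)=\bbF_q[z_1,\dots,z_m]\otimes\Lambda(\sigma_1,\dots,\sigma_m),
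\]
where the $\sigma_i$ are the coordinates of $C$ and the $z_i$ are their Bocksteins. Fix a basis $\zeta_1=1,\zeta_2,\dots,\zeta_m$ of $\bbF_q$ over $\bbF_p$.

Let $M$ be a Hausdorff $(G\times C)$-space on which $G$ acts freely, and suppose that $Z=M/G$ has cohomology of finite type. For $\phi\in\Hom(C,G)$ put
\[
M_\phi=\{y\in M: cy=\phi(c)y\text{ for all }c\in C\},\qquad Z_\phi=M_\phi/G.
\]
The group $C$ acts trivially on $Z_\phi\subseteq Z$. We define a ring homomorphism
\[
\rho_\phi\colon H_C^*(Z)\longrightarrow H_C^*(Z_\phi)=H^*(BC)\otimes H^*(Z_\phi)\longrightarrow H^*(Z_\phi)
\]
by restricting and then setting $\sigma_i=0$ and $z_i=\zeta_i$. It does not preserve degrees. Let $\rho=(\rho_\phi)_\phi$, a map to the graded vector space $W=\bigoplus_\phi H^*(Z_\phi)$.

The classes $s_j$ and $x_j$ define classes, denoted by the same letters, in $H_C^*(Z)=H^*_{G\times C}(M)$ and in $H^*(Z_\phi)=H_G^*(M_\phi)$. Write $s_j\circ\phi=\sum_i\phi_{ji}\sigma_i$ and $\phi_j=\sum_i\phi_{ji}\zeta_i$. Then $\phi\mapsto(\phi_1,\dots,\phi_r)$ is a bijection $\Hom(C,G)\to\bbF_q^r$.

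The group $G\times C$ acts on $M_\phi$ through the homomorphism $(g,c)\mapsto g\phi(c)$. So the class $s_j+\sum_i\phi_{ji}\sigma_i\in H^1_C(Z)$ restricts to $1\otimes s_j$, and its Bockstein restricts to $1\otimes x_j$. Therefore
\begin{equation}\label{eq:rho}
\rho_\phi(s_j)=s_j,\qquad\rho_\phi(x_j)=x_j-\phi_j.
\end{equation}

\begin{prop}\label{prop:smith}
Let $\{a_i\}$ be a family of homogeneous classes in $H_C^*(Z)$. Suppose that $\rho(a_i)=w_i+(\text{terms of degree}>\deg w_i)$, where the $w_i\in W$ are homogeneous and linearly independent. Then $P_Z(t)\geq\sum_it^{\deg a_i}$.
\end{prop}

\begin{proof}
We may assume that the family is finite. The $\rho(a_i)$ are linearly independent over $\bbF_q$. Restrict the $a_i$ to the free module $H^*(BC)\otimes W$ and reduce modulo the $\sigma$'s. The resulting elements are independent over $\bbF_q[z_1,\dots,z_m]$, because some maximal minor of their coefficient matrix is nonzero at $(\zeta_1,\dots,\zeta_m)$. Looking at the terms of lowest order in the $\sigma$'s in a possible relation, we see that the $a_i$ are independent over $H^*(BC)$. Hence
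\[
P_{BC}(t)\sum_it^{\deg a_i}\leq P_{H_C^*(Z)}(t)\leq P_{BC}(t)P_Z(t),
\]
where the second inequality is Lemma \ref{lem:serre}.
\end{proof}

Our first application uses only classes coming from $B(G\times C)$.

\begin{prop}\label{prop:interpolation}
Let $Q_\phi$ be the image of $H^*(BG)\to H^*(Z_\phi)$. Then
\[
P_Z(t)\geq t^{2rq}\sum_{\phi}P_{Q_\phi}(t^q).
\]
\end{prop}

\begin{proof}
Consider the following homogeneous classes in $H_C^*(Z)$:
\[
e_\phi=\prod_{j=1}^r\bigl(z_1^{q-1}-(x_j+\phi_jz_1)^{q-1}\bigr),\qquad y_j=z_1^{q-1}x_j-x_j^q.
\]
By \eqref{eq:rho}, the component of $\rho_\psi(e_\phi)$ in degree zero is $1$ if $\psi=\phi$ and is $0$ otherwise. Also $\rho_\psi(y_j)=x_j-x_j^q$ for every $\psi$, because $\psi_j^q=\psi_j$.

For a monomial $b$ in the $x_j$ and $s_j$, let $\tilde b\in H_C^*(Z)$ be obtained by replacing each $x_j$ with $y_j$. Then $e_\phi\tilde b$ has degree at most $2rq+q\deg b$. Up to terms of degree greater than $\deg b$, its image under $\rho$ is the class $b$ in the summand $H^*(Z_\phi)$. For each $\phi$ let $b$ run over a set of monomials whose images form a basis of $Q_\phi$, and apply Proposition \ref{prop:smith}.
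\end{proof}

For the cyclic power of $X$, Steenrod's construction supplies more classes.

\begin{prop}\label{prop:power}
We have
\[
\Bigl(\frac{1-t^{2p}}{1-t^2}\Bigr)^rP_Y(t^p)\leq P_Y(t)\,P_X(t)^{p-1}.
\]
\end{prop}

\begin{proof}
Take $m=1$ and $M=X^p$, with $G$ acting diagonally and $C$ permuting the factors cyclically. The first projection is a bundle $Z\to Y$ with fibre $X^{p-1}$ and structure group $G$. So $P_Z\leq P_YP_X^{p-1}$.

Each $M_\phi$ consists of the tuples $(y,gy,\dots,g^{p-1}y)$ for a fixed $g\in G$. Thus $Z_\phi\cong Y$, and the $C$-map $Z\to Y^p$ restricts on $Z_\phi$ to the diagonal. For $b\in H^j(Y)$, let $\hat b\in H_C^{pj}(Z)$ be the pullback of the external $p$-th power of $b$ in $H_C^{pj}(Y^p)$. On the diagonal this power restricts to a nonzero multiple of $z_1^{j(p-1)/2}\otimes b$, plus terms in which $b$ is replaced by a Steenrod operation of positive degree applied to $b$ \cite[Chapter VII]{se}. So $\rho_\phi(\hat b)=c_jb+(\text{higher terms})$, with $c_j\neq0$ independent of $\phi$.

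Let $b$ run over a homogeneous basis of $H^*(Y)$ and let $\alpha$ run over $\{0,\dots,p-1\}^r$. By \eqref{eq:rho}, the lowest term of $\rho(x^\alpha\hat b)$ is $\pm c_j(\phi_1^{\alpha_1}\cdots\phi_r^{\alpha_r}\,b)_\phi$. These terms are independent, since the monomials $\phi^\alpha$ form a basis of the functions on $\bbF_p^r$. By Proposition \ref{prop:smith}, $P_Z(t)$ is at least $\sum_{\alpha,b}t^{2|\alpha|+p\deg b}$, which is the left side of the claim.
\end{proof}

Letting $t\to1$ gives $p^r\leq2^{k(p-1)}$, the inequality of VandeBogert and Walker. In particular
\begin{equation}\label{eq:vw}
r\leq(p-1)k.
\end{equation}
A different choice of $t$ makes the dependence on $p$ logarithmic.

\begin{cor}\label{cor:logp}
We have $r\leq89\,\lambda\,k\log p$.
\end{cor}

\begin{proof}
We may assume $r\geq k$. Put $h(t)=(1-t^2)^rP_Y(t)$. Proposition \ref{prop:power} says that $h(t^p)\leq h(t)P_X(t)^{p-1}$. Since $h(0)=1$, iteration gives
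\[
1\leq h(t)\prod_{j\geq0}P_X(t^{p^j})^{p-1}.
\]
Take $t=p^{-1/n}$. Then $\log P_X(t^{p^j})\leq kp^{-p^j}$, and $\sum_jp^{-p^j}\leq1/(p-1)$. So $h(t)\geq e^{-k}\geq e^{-r}$. As $1-t^2\leq(2\log p)/n$, Proposition \ref{prop:upper} yields
\[
\Bigl(\frac{n}{2e\log p}\Bigr)^r\leq P_Y(t)\leq\Bigl(\frac{6e\,d}{r}\Bigr)^r.
\]
Hence $r\leq12e^2(d/n)\log p$, and $12e^2<89$.
\end{proof}

\section{Maps from Tori}\label{sect:tori}

Fix an integer $m$ with $1\leq m\leq n/2$, and put $\nu=n-m\geq n/2$. Let $T=(S^1)^m$, and let $C\cong(\bbZ/p)^m$ be its subgroup of elements of order dividing $p$. We apply Section \ref{sect:smith} to
\[
M=\Map(T,X),
\]
where $G$ acts on the target and $C$ acts by translations of the source. Put
\[
\Pi(t)=\prod_{j=1}^mP_{\Omega^jX}(t)^{\binom mj}.
\]

\begin{lem}\label{lem:tower}
Every $M_\phi$ is nonempty and connected, and $P_{M_\phi}\leq P_X\Pi$. Moreover $P_Z\leq P_Y\Pi$.
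\end{lem}

\begin{proof}
Let $C$ act on $X$ through $\phi$. Then $M_\phi$ is the space of $C$-maps $T\to X$, that is, the space of sections of a bundle with fibre $X$ over the torus $T/C$. Give this torus its cell structure with $\binom mj$ cells of dimension $j$, and attach the cells one at a time in order of dimension.

The sections over the vertex form a copy of $X$. Attaching a $j$-cell with $j\geq1$ gives a fibration of section spaces. Its fibre is equivalent to $\Omega^jX$, because $\pi_{j-1}(X)=0$. This fibre is connected, and it is simply connected for $j<m$. There is only one $m$-cell, so every base in the tower is simply connected. The first assertion now follows from Lemma \ref{lem:serre}.

The same tower shows that the space of pointed maps $T\to X$ has Poincar\'e series at most $\Pi$. This space is the fibre of the fibration $Z\to Y$ given by evaluation at the origin, and $\pi_1(Y)=G$. So Lemma \ref{lem:serre} gives $P_Z\leq P_Y\Pi$.
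\end{proof}

\begin{lem}\label{lem:loops}
(i) If $t^\nu=1/(10\cdot3^mk)$, then $P_X(t)\Pi(t)\leq3/2$.

(ii) If $t^\nu=e^{-1/R}$ with $1\leq R\leq p^m$, then $\Pi(t)\leq(1+R)^{2\cdot12^mk}$. For $m=1$ we have the better bound $\Pi(t)\leq(1+R)^k$.
\end{lem}

\begin{proof}
Put $\ell(y)=-\log(1-y)$ and $\Phi(y)=\sum_{a\geq0}4^a\ell(y^{p^a})$. We claim that
\begin{equation}\label{eq:cohen}
\log P_{\Omega^jS^N}(t)\leq2^j\Phi(t^\nu)\qquad\text{for }0\leq j\leq m\text{ and }N\geq n.
\end{equation}
For $j=0,1$ this is clear, since the series are $1+t^N$ and $(1-t^{N-1})^{-1}$.

For $j\geq2$ we use F.~Cohen's computation \cite[Part III, \S3]{clm}. It states that $H_*(\Omega^jS^N)$ is a free graded-commutative algebra on certain classes of the form
\[
\beta^{\epsilon_1}Q_{i_1}\cdots\beta^{\epsilon_a}Q_{i_a}y,\qquad a\geq0,\quad\epsilon_l\in\{0,1\},\quad1\leq i_1\leq\dots\leq i_a\leq j-1.
\]
Here $y$ is the fundamental class, of degree $N-j$, or its Browder bracket with itself, of degree $2N-j-1$. The operation $\beta^\epsilon Q_i$ takes degree $b$ to degree $pb+i(p-1)-\epsilon$. Thus there are at most $2\cdot2^a\binom{a+j-2}{a}\leq2^j4^a$ generators involving $a$ operations, and each has degree at least $p^a\nu$. This proves \eqref{eq:cohen}. Summing over the spheres and the cells, we get
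\[
\log\bigl(P_X(t)\Pi(t)\bigr)\leq3^mk\,\Phi(t^\nu).
\]

For $y\leq1/3$ we have $\ell(y)\leq2y$. Since $p^a\geq2a+1$, this gives $\Phi(y)\leq2y/(1-4y^2)\leq4y$. Part (i) follows, because $e^{0.4}<3/2$.

Now let $y=e^{-1/R}$, so that $\ell(y)\leq\log(1+R)$. The terms of $\Phi(y)$ with $a\leq m$ sum to at most $\frac43\,4^m\log(1+R)$. Since $R\leq p^m$, the remaining terms sum to at most
\[
4^m\sum_{b\geq1}2\cdot4^be^{-3^b}<0.41\cdot4^m<\tfrac23\,4^m\log(1+R).
\]
So $\Phi(y)\leq2\cdot4^m\log(1+R)$, which gives the first bound in (ii). For $m=1$ we have directly $\Pi(t)=\prod_i(1-t^{n_i-1})^{-1}\leq(1-y)^{-k}\leq(1+R)^k$.
\end{proof}

We can now compare the lower bound for $P_Z$ with the upper bound.

\begin{prop}\label{prop:key}
Put $\mu=\min\{\nu,\log(10\cdot3^mk)\}$ and $R=p^m/\mu$. If $r>k$ and $R\geq1$, then
\[
\Bigl(\frac{R}{350\lambda}\Bigr)^r\leq
\begin{cases}
(1+R)^k&\text{if }m=1,\\
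(1+R)^{2\cdot12^mk}&\text{for every }m.
\end{cases}
\]
\end{prop}

\begin{proof}
Let $q=p^m$, $u=e^{-\mu/\nu}$ and $t=u^{1/q}$. Then $u\geq1/e$ and $t^\nu=e^{-1/R}$. We first show that every $\phi$ satisfies
\[
P_{Q_\phi}(u)\geq\tfrac12(\nu/\mu)^r.
\]
If $\mu=\nu$, this holds because $Z_\phi$ is nonempty. Otherwise $u^\nu=1/(10\cdot3^mk)$, so $P_{M_\phi}(u)\leq3/2$ by Lemmas \ref{lem:tower} and \ref{lem:loops}(i). Lemma \ref{lem:serre} for the Borel fibration of $M_\phi$ then gives $P_{Q_\phi}(u)\geq\frac12(1-u)^{-r}$, and $1-u\leq\mu/\nu$.

There are $q^r$ homomorphisms $\phi$. Proposition \ref{prop:interpolation} therefore gives
\[
P_Z(t)\geq\tfrac12\,u^{2r}q^r(\nu/\mu)^r\geq\tfrac12\,(R\nu/e^2)^r.
\]
On the other hand $d/r\leq\lambda n\leq2\lambda\nu$. So Lemma \ref{lem:tower} and Proposition \ref{prop:upper} give
\[
P_Z(t)\leq P_Y(1)\,\Pi(t)\leq(12e\lambda\nu)^r\,\Pi(t).
\]
The powers of $\nu$ cancel, leaving $(R/(12e^3\lambda))^r\leq2\,\Pi(t)$. Since $r\geq2$ and $12\sqrt2\,e^3<350$, we get $(R/(350\lambda))^r\leq\Pi(t)$. Finally $R\leq p^m$ because $\mu\geq1$, so Lemma \ref{lem:loops}(ii) applies.
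\end{proof}

\section{Proofs of the Main Theorems}\label{sect:proofs}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We may assume $r>k$. Apply Proposition \ref{prop:key} with $m=1$. By hypothesis $R\geq(700\lambda)^{1+1/\varepsilon}$. Since $1+R\leq2R$, the proposition gives
\[
R^{r-k}\leq(350\lambda)^r2^k\leq(700\lambda)^r.
\]
Hence $(1+1/\varepsilon)(r-k)\leq r$, which is equivalent to $r\leq(1+\varepsilon)k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) If $n=1$, then $r\leq2d=2\lambda k$ by Lemma \ref{lem:browder}. If $n\geq2$ and $p\geq\Theta$, then $r\leq2k$ by Theorem \ref{thm:sharp} with $\varepsilon=1$. If $p<\Theta$, the claim follows from Corollary \ref{cor:logp}.

(ii) If $p\leq\Theta^{2/m}$, the claim follows from \eqref{eq:vw}. So assume that $p^m>\Theta^2$ and $r>k$. In Proposition \ref{prop:key} we have $\mu\leq m\log(30k)$ and $m\leq p^{m/2}$. Thus
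\[
R\geq p^{m/2}/\log(30k)\geq(700\lambda)^2,
\]
and so $R/(350\lambda)\geq2\sqrt R\geq\sqrt{1+R}$. The proposition now gives $r/2\leq2\cdot12^mk$.
\end{proof}

We finish with Theorem \ref{thm:exact}, where the action is no longer assumed to be free. We use the standard theory of commutative algebras in symmetric monoidal stable $\infty$-categories \cite{lurie}.

Let $\cD$ be the derived $\infty$-category of cochain complexes of $\bbF_pG$-modules, with the tensor product over $\bbF_p$. A \emph{filtered object} is a sequence $F_0\to F_1\to\cdots$ in $\cD$. We call the index the \emph{weight}, put $F_w=0$ for $w<0$, and write $\gr_wF$ for the cofibre of $F_{w-1}\to F_w$. Filtered objects are symmetric monoidal under Day convolution, and $\gr$ preserves tensor products and colimits. As weights are nonnegative, a map which is an equivalence in weights at most $d$ remains so after taking a tensor product or a relative tensor product.

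The cochains $C^*(X)$ form a commutative algebra in $\cD$. The truncations $A_w=\tau^{\leq w}C^*(X)$ form a filtered commutative algebra $A$. Indeed, on filtered objects $F$ with $H^i(F_w)=0$ for $i>w$, the colimit functor is symmetric monoidal, and its right adjoint is the tower of truncations. We have $H^*(\gr A)=H^*(X)$ as rings, with $H^w(X)$ in weight $w$.

\begin{prop}\label{prop:cones}
Suppose that $n_1\leq\dots\leq n_k$ are odd and $d<pn$. Then there are objects $N_0=\bbF_p,N_1,\dots,N_k\simeq C^*(X)$ of $\cD$ and cofibre sequences
\[
N_j[-n_{j+1}-1]\longrightarrow N_j\longrightarrow N_{j+1}\qquad(0\leq j<k).
\]
\end{prop}

\begin{proof}
We construct classes $v_j\in H^{n_j}(X)$, independent modulo decomposables, and maps of filtered commutative algebras $B^j\to A$ with the following property.
\begin{quote}
$(*)$ The map $\bigoplus_{w\leq d}H^*(\gr_wB^j)\to H^*(X)$ is injective, and its image is the subalgebra $\Lambda_j$ generated by $v_1,\dots,v_j$.
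\end{quote}
Such classes extend to a set of $k$ odd-degree generators of the exterior algebra $H^*(X)$. So $\Lambda_j$ is exterior, of dimension $2^j$. We start with the unit algebra $B^0$.

Suppose that $B^j$ is given and $j<k$. Put $a=n_{j+1}$. The subalgebra $\Lambda_j$ contains all classes of degree less than $a$, hence all decomposables of degree $a$. The $G$-module $U=H^a(X)/\Lambda_j^a$ is nonzero. By $(*)$, the fibre $F$ of $B^j\to A$ satisfies $F_a\simeq U[-a-1]$. Since $G$ is a $p$-group, $U$ has a nonzero fixed vector. Let $v_{j+1}\in H^a(X)$ represent it.

Let $E$ be the filtered object which is $0$ in weights less than $a$ and is constant, equal to $\bbF_p[-a-1]$, from weight $a$ on. The fixed vector defines a map $E\to F$. This is a map $f\colon E\to B^j$ together with a null-homotopy of its composite to $A$. Let $S=\bigoplus_i\Sym^iE$ be the free commutative algebra on $E$, where $\Sym^iE=(E^{\otimes i})_{h\Sigma_i}$. Define
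\[
B^{j+1}=B^j\otimes_S\bbF_p,
\]
using $f$ and the augmentation of $S$. The null-homotopy extends $B^j\to A$ to an algebra map $B^{j+1}\to A$.

Since $a+1$ is even, $\Sigma_i$ acts trivially on the cohomology of $E^{\otimes i}$. For $i<p$ its order is prime to $p$, so $E^{\otimes i}\to\Sym^iE$ is an equivalence. Hence the multiplication $E\otimes\Sym^{i-1}E\to\Sym^iE$ is an equivalence for $1\leq i<p$. For $i\geq p$ its source and target vanish in weights at most $d$, because $d<pa$. So the cofibre of the $S$-module map $E\otimes S\to S$ maps to $\bbF_p$ by an equivalence in weights at most $d$. Tensoring with $B^j$ over $S$ gives cofibre sequences, compatible as $w$ varies,
\begin{equation}\label{eq:cofibre}
B^j_{w-a}[-a-1]\longrightarrow B^j_w\longrightarrow B^{j+1}_w\qquad(w\leq d).
\end{equation}

It follows that $\bigoplus_{w\leq d}H^*(\gr_wB^{j+1})$ has dimension at most $2^{j+1}$. Its image in $H^*(X)$ is a subalgebra, because $\gr_wA=0$ for $w>d$, and this subalgebra contains $\Lambda_j$. To see that it contains $v_{j+1}$, note that the cofibre of $f$ maps to $B^{j+1}$ over $A$. In weight $a$, its associated graded has cohomology $\Lambda_j^a$ together with one more class of degree $a$. By the choice of $E\to F$, this class maps to $\pm v_{j+1}$ modulo $\Lambda_j$. So the image contains $\Lambda_{j+1}$, and comparing dimensions proves $(*)$ for $j+1$.

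Finally put $N_j=B^j_d$. By $(*)$ we have $N_k\simeq A_d\simeq C^*(X)$. Also by $(*)$, the map $B^j_w\to B^j_d$ is an equivalence whenever $n_1+\dots+n_j\leq w\leq d$. This applies to $w=d-n_{j+1}$, so \eqref{eq:cofibre} in weight $d$ is the required sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Let $P_j(t)$ be the Poincar\'e series of the hypercohomology $H^*(G;N_j)$. It converges for $0<t<1$, since $N_j$ has finite-dimensional cohomology. The long exact sequences from Proposition \ref{prop:cones} give $P_j(t)\leq t^{n_{j+1}+1}P_j(t)+P_{j+1}(t)$. Therefore
\[
P_{H_G^*(X)}(t)=P_k(t)\geq\frac{\prod_{j=1}^k(1-t^{n_j+1})}{(1-t)^r}.
\]
If the action is free, the left side is a polynomial, and letting $t\to1$ gives $r\leq k$. In general, Quillen's theorem \cite[Theorem 7.7]{quillen} says that the order of the pole of $P_{H_G^*(X)}$ at $t=1$ is the largest rank of an isotropy subgroup. By the inequality, this order is at least $r-k$.
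\end{proof}

\end{document}
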